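\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\theoremstyle{remark}
\newtheorem{eg}[defin]{Example}
\newtheorem{quest}[defin]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Wr}{\operatorname{Wr}}

\title[A uniform zero estimate along one-parameter subgroups]{A uniform zero estimate along one-parameter subgroups of commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tijdeman's theorem bounds the number of zeros of an exponential polynomial in a disc, with no arithmetic condition on the frequencies.
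We study the same problem for elliptic, quasi-elliptic and abelian functions.

We show that in a commutative algebraic group of dimension $n$, a unit disc in any translate of any one-parameter subgroup has $O (D^n \sqrt{\log D})$ isolated intersections with a hypersurface of degree $D$.
The exponent $n$ is optimal, and the constant is independent of the subgroup and of the translate.
On discs of radius $(\log D)^{-1/2}$ we obtain the exact order $O (D^n)$.

The proof combines the theta group symmetry of osculating flags with the formula of Karp--Purbhoo for the inverse Wronski problem.
The case of Weierstrass functions is written out in the Appendix.
\end{abstract}

\maketitle

\tableofcontents

\section{Main results}

We ask how often a piece of a one-parameter subgroup of a commutative algebraic group can meet a hypersurface of large degree.
The argument has three parts.

The first part, section \ref{sec:theta}, concerns the space of theta functions of level $d$, whose dimension we denote by $N$.
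A direction $v$ in the Lie algebra gives $N$ quasi-psh functions on the abelian quotient of the group, which we call \textit{osculating potentials}.
Their size depends on the Diophantine nature of $v$, and we make no attempt to control it.
However, they are invariant under the $d$-torsion points, and this reduces their typical oscillation from $Nd$ to $N/d$.

The second part, section \ref{sec:prop}, uses this small oscillation to control a theta function on a large disc of a well chosen leaf by $N$ Taylor coefficients at a single point.

The last part, section \ref{sec:wr}, turns this estimate at large scale into a count of zeros at small scale.
Jensen's formula would lose a power of the degree here.
We use instead an inequality between a space of functions and the zeros of its Wronskian.

Throughout, $G$ is a connected commutative algebraic group over $\C$ of dimension $n \ge 1$, embedded in $\mathbb{P}^m$ as a locally closed subvariety.
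We fix a Hermitian norm on its Lie algebra $\g$ and a holomorphic lift $\Theta: \g \to \C^{m+1} \setminus 0$ of the exponential map.
A vector $v \in \g$ is called \textit{dense} if $\exp (\C v)$ is Zariski dense in $G$.
For $f \not\equiv 0$, we write $\mathcal{Z} (f; r)$ for the number of zeros of $f$ in $|z| \le r$, counted with multiplicity.
The letter $C$ denotes positive constants which may change from line to line.
They depend only on $G$ and on choices fixed once for $G$, and never on a degree, a direction, a base point or a radius.

\subsection{Zero estimate along one-parameter subgroups}

\subsubsection{Introduction to the problem}

Tijdeman \cite{Tij} proved that a nonzero function $\sum_k P_k (z) e^{\omega_k z}$ with $\sum_k (1 + \deg P_k) = N$ has at most
\[ 3 (N-1) + 4 r \max_k |\omega_k| \]
zeros in a disc of radius $r$.
The distances between the $\omega_k$ do not appear.
This settles our question for linear groups.

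For general $G$, the multiplicity estimates of transcendence theory \cite{BM, MW, Phi, Nes} bound the order of vanishing of $P (\Theta (x + zv))$ at one point by $C (\deg P)^n$.
They say nothing about zeros scattered in a disc of given radius.
The usual way to count such zeros is to bound the function from below in terms of the coefficients of $P$ and to apply Jensen's formula.
This needs an arithmetic assumption on $v$, since no uniform lower bound exists when $v$ approaches the Lie algebra of a proper algebraic subgroup (see Example \ref{eg:degenerate}).
The problem is to reach the exponent $n$ with no such assumption.

\subsubsection{The uniform zero estimate}

\begin{thm}[Summary of section \ref{sec:proof}]
\label{thm:main}
Let $x, v \in \g$ with $|v| \le 1$, and let $P$ be a homogeneous polynomial of degree $D \ge 1$.
If $f (z) = P (\Theta (x + zv))$ is not identically zero, then for every $r > 0$ we have
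\[ \mathcal{Z} (f; r) \le C \Big( D^n + D^n r \sqrt{\log 2D} + D r^2 \Big). \]
\end{thm}

For dense $v$, linear algebra gives a polynomial $P$ for which $f$ has a zero of order at least $C^{-1} D^n - 1$.
So the bound has the optimal order for $r \le (\log 2D)^{-1/2}$, and is optimal up to the factor $\sqrt{\log 2D}$ on the unit disc.
When $G$ is an abelian variety and $|v| = 1$, the average of $\mathcal{Z} (f; r)$ over $x$ is comparable to $D r^2$, so the last term is also needed.

Our method does not decide whether the middle term is needed.

\begin{quest}
Do we always have $\mathcal{Z} (f; r) \le C (D^n + D r^2)$?
\end{quest}

Theorem \ref{thm:main} gives a count of algebraic points which is uniform in the direction.

\begin{cor}[Summary of section \ref{sec:points}]
\label{cor:points}
Assume $n \ge 2$.
Let $v$ be a dense vector with $|v| \le 1$, let $F \subset \C$ be a number field of degree $\delta$, and let $h \ge 2$.
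Then the number of $z$ with $|z| \le 1$ such that $\exp (zv)$ lies in $\mathbb{P}^m (F)$ and has absolute logarithmic height at most $h$ is bounded by
\[ C (\delta h)^{\frac{n}{n-1}} \sqrt{\log (\delta h)}. \]
\end{cor}

\subsection{Propagation of jets}

In section \ref{sec:model} we introduce the space $V_d$ of theta functions of level $d$ on $\g$.
Its dimension $N$ is comparable to $d^n$.
For $s \in V_d$, the function $\rho_x s (z)$ is $s (x + zv)$ multiplied by an explicit nowhere vanishing factor.
For an entire function $f$ we put
\[ j_w (f) := \max_{0 \le i < N} \frac{|f^{(i)} (w)|}{i!}. \]
For a power of two $R \ge 2$, we denote by $S_R \subset \C$ the union of the origin and the circles $|w| = 1, 2, 4, \ldots, R$.

\begin{thm}[Summary of section \ref{sec:theta} and section \ref{sec:prop}]
\label{thm:prop}
Let $v$ be a dense unit vector, $d \ge 2$, and let $R \ge 2$ be a power of two.
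There is $x \in \g$ such that the $N$-dimensional space $\F = \rho_x V_d$ and its Wronskian $W$ have the following properties.
\begin{enumerate}
\item For $f \in \F$ and $w \in S_R$,
\[ \sup_{|z| \le 4R} |f (z)| \le \exp \Big( C d R^2 + C \frac{N^2}{d} \log (NR) \Big) \, j_w (f). \]

\item For $z \in \C$,
\[ \log \Big| \frac{W (z)}{W (0)} \Big| \le C \frac{N}{d} \log (NR) + C N d (1 + |z|^2). \]
\end{enumerate}
\end{thm}

\subsection{Wronskian and number of zeros}

The other ingredient involves no group.

\begin{thm}[Summary of section \ref{sec:KP} and section \ref{sec:trunc}]
\label{thm:wr}
Let $\F$ be a space of entire functions of dimension $N \ge 2$ with Wronskian $W$, and let $R \ge 2$ be a power of two.
Assume that for some $M \ge N \log N$ and $H_0, H \ge 0$ we have
\begin{enumerate}
\item[(a)] $\sup_{|z| \le 4R} |f (z)| \le e^M j_w (f)$ for $f \in \F$ and $w \in S_R$,

\item[(b)] $\log |W (z)/W (0)| \le H_0 + H |z|^2$ for $|z| \le R$.
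\end{enumerate}
Let $1/N \le r \le R/5$, and let $\F_0 \subset \F$ be a subspace all of whose nonzero elements satisfy $\mathcal{Z} (f; r) \ge U$.
Then, with an absolute constant $C$,
\[ U \dim \F_0 \le C \Big( N^2 + H_0 + H + H r R + N M \frac{r}{R} \Big). \]
\end{thm}

The important feature is the factor $r/R$ in front of $M$, where Jensen's formula gives only $1/\log (R/r)$.
In our application the last two terms balance at $R \approx (N/d) \sqrt{\log N}$.

\subsection{Relation to other works}

One-parameter subgroups are trajectories of polynomial vector fields.
For general trajectories, Novikov--Yakovenko \cite{NY} obtained a uniform bound of iterated exponential size.
For vector fields over $\bar{\mathbb{Q}}$ with constructible orbits, Binyamini \cite{Bin} obtained a polynomial bound, which reads $D^{2n (n+1)} \log D$ for a Zariski dense trajectory in dimension $n$.
Its constant depends on the trajectory.
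Recently, Binyamini--Salant \cite{BS} proved sharp zero estimates for vector fields over $\bar{\mathbb{Q}}$ under a global version of Nesterenko's D-property.
Their class of equations is much wider than ours.
Theorem \ref{thm:main} differs in that it has no arithmetic hypothesis and is uniform in the vector field.

Pfaffian methods give uniform polynomial bounds with larger exponents.
For $P (z, \wp (z))$, where $n = 2$, Jones--Schmidt \cite{JS} obtained the exponent $11$, uniformly even in the lattice.
The exponent $2$ is known in this particular case for a fixed lattice (see the references in \cite{JS}), and uniformly for rectangular lattices \cite{Arm}.

Our one deep input is the theorem of Karp--Purbhoo \cite{KP}, which builds on Mukhin--Tarasov--Varchenko \cite{MTV}.
The idea of using it to bound functions by the zeros of their Wronskian is due to Eremenko--Zhang \cite{EZ}, who applied it to holomorphic curves with few inflection points.
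The Frenet frames and the Frobenius factorization in section \ref{sec:prop} are classical, and Lemma \ref{lem:cartan} is a standard variant of Cartan's lemma.
Corollary \ref{cor:points} is deduced by the determinant method of Bombieri--Pila \cite{BP}.

\section{Theta functions and osculating potentials}
\label{sec:theta}

\subsection{Preliminaries}
\label{sec:model}

We refer to \cite{Mum, Ser} for the facts on algebraic groups used here.

\subsubsection{Coordinates}

There is an exact sequence
\[ 0 \to \Ga^{n_a} \times \Gm^{n_m} \to G \xrightarrow{\pi} A \to 0, \]
where $A = \C^g/\Lambda$ is an abelian variety, possibly a point.
Fix an ample line bundle $L$ on $A$.
By the Appell--Humbert theorem, we can choose linear coordinates so that $\operatorname{Im} \langle \Lambda, \Lambda \rangle \subset \pi \mathbb{Z}$ for $\langle y, y' \rangle = \sum y_i \bar{y}'_i$, and so that the sections of $L^d$ are the entire functions with
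\[ s (y + \lambda) = \chi (\lambda)^d e^{d \langle y, \lambda \rangle + d |\lambda|^2/2} s (y) \qquad (\lambda \in \Lambda). \]
Here $|\chi (\lambda)| = 1$.

We write points of $\g$ as $x = (y, u, t) \in \C^g \times \C^{n_a} \times \C^{n_m}$ and use the standard norm.
The group $\Omega = \ker \exp$ projects onto $\Lambda$ with kernel $2 \pi i \mathbb{Z}^{n_m}$.
For $(\lambda, u, t) \in \Omega$, both $u$ and $\operatorname{Re} t$ are additive functions of $\lambda$, and so extend to real linear maps on $\C^g$.
We subtract suitable complex linear functions of $y$ from $u$ and $t$.
After this change, every $\omega \in \Omega$ has the form
\[ \omega = (\lambda, \eta (\lambda), t), \qquad \operatorname{Re} t = 0, \]
where $\eta: \C^g \to \C^{n_a}$ is conjugate linear.

\subsubsection{Theta functions}

Let $\mathcal{P}_d$ be the span of the functions $u^\alpha e^{\beta \cdot t}$ with $|\alpha| \le d$ and $\beta \in \{ -d, \ldots, d \}^{n_m}$.
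For $x = (y, u, t)$, we define the \textit{translation of level $d$} by
\[ (T_x s) (x') := s (x + x') \, e^{-d \langle y', y \rangle - d |y|^2/2}, \qquad x' = (y', u', t'). \]
A direct computation gives
\begin{equation}
\label{eq:heis}
T_{x_1} T_{x_2} = e^{-i d \operatorname{Im} \langle y_1, y_2 \rangle} T_{x_1 + x_2}.
\end{equation}

\begin{defin}
For $y \in \C^g$, we denote by $V_d (y)$ the space of entire functions $s$ on $\g$ such that $s (y', \cdot, \cdot) \in \mathcal{P}_d$ for every $y'$ and
\[ T_\omega s = \chi (\lambda)^d e^{2 i d \operatorname{Im} \langle y, \lambda \rangle} s \qquad \text{for every } \omega = (\lambda, \eta (\lambda), t) \in \Omega. \]
We put $V_d := V_d (0)$ and $N := \dim V_d$.
\end{defin}

The space $V_d (y)$ depends only on $y$ modulo $d^{-1} \Lambda$.
By (\ref{eq:heis}), $T_x$ maps $V_d (y')$ isomorphically onto $V_d (y' + y)$.
We also have $V_d \cdot V_{d'} \subset V_{d + d'}$, and the theorem of the square takes the form
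\begin{equation}
\label{eq:square}
V_D (y) \cdot V_D (-y) \subset V_{2D}.
\end{equation}

The representation $\mathcal{P}_d$ of $\Ga^{n_a} \times \Gm^{n_m}$ defines a subbundle $E_d \subset \pi_* \mathcal{O}_G$, and $V_d = H^0 (A, E_d \otimes L^d)$.
In particular, the elements of $V_d$ are algebraic sections of $\pi^* L^d$.
Since $E_d$ is an iterated extension of line bundles in $\mathrm{Pic}^0 (A)$, we get $N = d^g h^0 (L) \dim \mathcal{P}_d$.
Hence
\begin{equation}
\label{eq:dim}
C^{-1} d^n \le N \le C d^n, \qquad N \ge d.
\end{equation}

\subsubsection{A family of norms}

We declare the functions $u^\alpha e^{\beta \cdot t}/\sqrt{\alpha!}$ to be orthonormal in $\mathcal{P}_d$.
Then imaginary translations of $t$ are unitary.
On all the spaces $V_d (y)$ we use the same formula
\[ \| s \|^2 := \int_A \big\| s (y', \eta (y') + \cdot \,, \cdot) \big\|_{\mathcal{P}_d}^2 \, e^{-d |y'|^2} dy', \]
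whose integrand is $\Lambda$-periodic.
The operators $T_{(y, \eta (y), 0)}$ are isometries.
The derivatives $\partial_{u_i}$ and $\partial_{t_i}$ preserve $V_d$ and have norms at most $\sqrt{d}$ and $d$, respectively.

For $s \in V_d$ and $x = (y, u, t)$ we put
\begin{equation}
\label{eq:norm}
\| s \|_x := \| T_x s \| = \big\| \exp \big( (u - \eta (y)) \cdot \partial_u + t \cdot \partial_t \big) s \big\|.
\end{equation}
It follows that
\begin{equation}
\label{eq:lip}
\| s \|_{x + x'} \le e^{C d |x'|} \| s \|_x.
\end{equation}
We use the same symbol $\| \cdot \|_x$ for the induced norms on $\bigwedge^k V_d^*$.

\subsection{Osculating potentials}

\subsubsection{Periodicity and plurisubharmonicity}

Until the end of section \ref{sec:prop}, we fix $d \ge 2$ and a dense unit vector $v$, whose component in $\C^g$ we denote by $v_A$.
We put
\[ \rho_x s (z) := (T_x s) (zv). \]
Since $v$ is dense, $\rho_x$ is injective on $V_d$ for every $x$.
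By (\ref{eq:heis}), up to a constant factor of modulus one independent of $s$, we have
\begin{equation}
\label{eq:shift}
\rho_{x + wv} s (z) = \rho_x s (z + w) \exp \big( -d |v_A|^2 (z \bar{w} + |w|^2/2) \big).
\end{equation}

\begin{defin}[Osculating potential]
Let $\delta_{x, i} \in V_d^*$ be the functional $s \mapsto (\rho_x s)^{(i)} (0)$.
We put $\psi_0 := 0$ and
\[ \psi_k (x) := \log \| \delta_{x, 0} \wedge \dotsb \wedge \delta_{x, k-1} \|_x \qquad (1 \le k \le N). \]
\end{defin}

\begin{prop}
\label{prop:psi}
The function $\psi_k (x)$ depends only on $y$ modulo $d^{-1} \Lambda$.
The function $\psi_k (y) + C k d |y|^2$ is psh on $\C^g$ and is not identically $-\infty$.
\end{prop}

\begin{proof}
Via $T_x$, the number $e^{\psi_k (x)}$ is the norm of the wedge product of the functionals $s \mapsto \partial_v^i s (0)$, $i < k$, on the Hilbert space $V_d (y)$.
This proves the first claim.
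As $\rho_x$ is injective, the Wronskian of $\rho_x V_d$ is nonzero at some point $w$.
By (\ref{eq:shift}), all the $\psi_k (x + wv)$ are then finite.

To estimate the Levi form, take $x = (y, 0, 0)$.
Let $\Phi (y) \in \bigwedge^k V_d^*$ be the wedge product of the functionals $s \mapsto \partial_v^i s (x)$, $i < k$.
It is holomorphic in $y$, and the Leibniz rule gives $\delta_{x, 0} \wedge \dotsb \wedge \delta_{x, k-1} = e^{-k d |y|^2/2} \Phi (y)$.
By (\ref{eq:norm}) we get
\[ \psi_k (y) = \log \| e^{B (y)} \Phi (y) \| - k d |y|^2/2, \]
where $B (y)$ is the derivation of $\bigwedge^k V_d^*$ induced by the transpose of $\eta (y) \cdot \partial_u$.
The operators $B (y)$ commute with each other and are conjugate linear in $y$.
The commutator $[B (y), B (y)^*]$ is the derivation induced by an operator of norm at most $C d |y|^2$, so its norm is at most $C k d |y|^2$.

On a line $y_0 + \zeta y_1$, the function $\| e^{B (y)} \Phi (y) \|^2$ has the form $h (\zeta) = \| e^{\bar{\zeta} B} F (\zeta) \|^2$, with $B = B (y_1)$ and $F$ holomorphic.
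At $\zeta = 0$ we compute
\[ \partial h = \langle F' + B^* F, F \rangle, \qquad \partial \bar{\partial} h = \| F' + B^* F \|^2 + \| B F \|^2 - \| B^* F \|^2. \]
If $F (0) \neq 0$, the Cauchy--Schwarz inequality gives $\partial \bar{\partial} \log h \ge - \| [B, B^*] \|$.
Thus $\psi_k + C k d |y|^2$ is psh where it is finite.
It is continuous with values in $[-\infty, \infty)$, hence psh everywhere.
\end{proof}

\subsubsection{Good points}

\begin{lem}
\label{lem:cartan}
Assume $g \ge 1$ and fix $C_0 > 0$.
Let $\varphi \not\equiv -\infty$ be a $\Lambda$-periodic function such that $\varphi + C_0 |y|^2$ is psh, and let $0 < \varepsilon < 1/2$.
Then $\varphi \ge \sup \varphi - C \log (1/\varepsilon)$ on $A$ outside a countable union of balls, whose radii satisfy $\varrho_i \le 5$ and $\sum_i \varrho_i^{2g-1} \le C \varepsilon$.
\end{lem}

\begin{proof}
We may assume $\sup \varphi = 0$.
The mean value inequality on a large ball centered at a maximum point gives $\int_A |\varphi| \le C$.
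The Laplacian $\mu$ of $\varphi + C_0 |y|^2$ is a positive periodic measure of fixed mass on $A$.
Write $\mu_y (\varrho)$ for the mass of the ball of center $y$ and radius $\varrho$.
Lelong's monotonicity gives $\mu_y (\varrho) \le C \varrho^{2g-2}$ for $\varrho \le 1$, and Jensen's formula gives
\[ \varphi (y) \ge -C - C \int_0^1 \mu_y (\varrho) \varrho^{1-2g} d\varrho. \]
Suppose $\mu_y (\varrho) \le \varrho^{2g-1}/\varepsilon$ for all $\varrho \le 1$.
Splitting the integral at $\varepsilon$, we see that it is at most $1 + C \log (1/\varepsilon)$.

Each remaining point of a bounded fundamental domain is the center of a ball with $\varrho \le 1$ and $\varrho^{2g-1} < \varepsilon \mu_y (\varrho)$.
By Vitali's lemma, there is a disjoint subfamily whose five-fold dilates cover these points.
The total mass of this subfamily is at most $C$, which proves the claim.
\end{proof}

Let $R \ge 2$ be a power of two.
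Let $\Gamma \subset \C$ be the union of $S_{4R}$ and the segment $[0, 4R]$.
It is connected, and its length is at most $60 R$.
We put
\[ m_k := \sup \psi_k, \qquad K := (NR)^{C_1 N/d}, \]
where $C_1 \ge 1$ is the constant fixed in the next proposition.
We call $x \in \g$ \textit{good} if
\[ m_k - \log K \le \psi_k (x) \le m_k \qquad (0 \le k \le N). \]
Since $K \ge NR \ge 4$ and $N \ge d$, constants and fixed powers of $N, d, R$ can be absorbed into $K^C$.

\begin{prop}
\label{prop:good}
If $C_1$ is large enough, independently of $d, v$ and $R$, then there is $x \in \g$ such that $x + wv$ is good for every $w \in \Gamma$.
\end{prop}

\begin{proof}
If $g = 0$, the $\psi_k$ are constant, so we assume $g \ge 1$.
By Proposition \ref{prop:psi}, the functions
\[ \varphi_k (y) := \frac{d}{N} \psi_k (y/d) \]
satisfy the assumption of Lemma \ref{lem:cartan} with a fixed $C_0$.
The set of $y \in A$ for which the curve $y + d \Gamma v_A$ meets a given ball of radius $\varrho \le 5$ has volume at most $C d R \varrho^{2g-1}$.
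Apply the lemma to $\varphi_1, \ldots, \varphi_N$ with $\varepsilon = c/(N d R)$ for a small fixed $c > 0$.
Then there is $y$ for which this curve avoids all the exceptional balls.
Since $\log (1/\varepsilon) \le C \log (NR)$, the point $x = (y/d, 0, 0)$ has the required property.
\end{proof}

\section{Propagation of jets along a leaf}
\label{sec:prop}

\subsection{A norm adapted to the osculating flag}

\subsubsection{Frenet basis}

Let $x$ be a good point.
The subspace
\[ Z_k (x) := \{ s \in V_d ~|~ \operatorname{ord}_0 \rho_x s \ge k \} \]
has codimension $k$ for $0 \le k \le N$.
Take a basis $s_0, \ldots, s_{N-1}$, orthonormal for $\| \cdot \|_x$, with $s_k \in Z_k (x)$, and put $f_k := \rho_x s_k$.
The matrix $(f_k^{(i)} (0))$ is triangular, so
\[ |f_k^{(k)} (0)| = e^{\psi_{k+1} (x) - \psi_k (x)}. \]
For $s = \sum c_i s_i$ and $1 \le k \le N$, the distance from $s$ to $Z_k (x)$ in the norm $\| \cdot \|_x$ is
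\[ p_k (s, x) := \Big( \sum_{i < k} |c_i|^2 \Big)^{1/2}. \]
We put
\[ \kappa_k := e^{m_k - m_{k-1}}, \qquad [s]_x := \max_{1 \le k \le N} \kappa_k \, p_k (s, x). \]
The weights $\kappa_k$ may be arbitrarily small, depending on $v$, but they do not depend on $x$.

For $1 \le k < N$ we also put
\[ b_k (x) := \Big| \frac{f_k^{(k)} (0)}{f_{k-1}^{(k-1)} (0)} \Big| = e^{\psi_{k+1} (x) - 2 \psi_k (x) + \psi_{k-1} (x)}. \]
Since $x$ is good, we have
\begin{equation}
\label{eq:b}
K^{-2} \frac{\kappa_{k+1}}{\kappa_k} \le b_k (x) \le K^2 \frac{\kappa_{k+1}}{\kappa_k}.
\end{equation}

\subsubsection{Variation along a path}

\begin{lem}
\label{lem:path}
Suppose $x$ and $x'$ are joined in $x + \C v$ by a piecewise smooth path of length $\ell$ consisting of good points.
Then for every $s \in V_d$ we have
\[ [s]_{x'} \le e^{C d \ell} (1 + \ell K^2)^N [s]_x. \]
\end{lem}

\begin{proof}
We first work at one good point $x$.
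Let $1 \le k < N$, and for small $w \in \C$ consider
\[ s' := \sum_{i \ge k} c_i s_i - w c_k \frac{f_k^{(k)} (0)}{f_{k-1}^{(k-1)} (0)} s_{k-1}. \]
The derivatives of $\rho_x s'$ of order less than $k$ at the point $w$ are $O (|w|^2)$.
Adding a combination of $s_0, \ldots, s_{k-1}$ of size $O (|w|^2)$ to $s'$, we therefore obtain an element of $Z_k (x + wv)$.
Together with (\ref{eq:lip}), this gives
\[ p_k (s, x + wv) \le e^{C d |w|} \Big( p_k (s, x) + |w| \, b_k (x) \, p_{k+1} (s, x) + O (|w|^2) \Big). \]
For $k = N$ we have $p_N (s, x) = \| s \|_x$, to which (\ref{eq:lip}) applies directly.

Parametrize the path as $x (\tau)$ by arc length and put $q_k (\tau) := e^{-C d \tau} \kappa_k p_k (s, x (\tau))$.
These functions are continuous, and $q_N$ is non-increasing.
For $k < N$, the upper right Dini derivative of $q_k$ is at most $K^2 q_{k+1}$ by (\ref{eq:b}).
Hence $\max q_k \le [s]_x + \ell K^2 \max q_{k+1}$, and the claim follows by descending induction on $k$.
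\end{proof}

\subsubsection{Comparison with jets}

Let $x$ be good, and let $\widetilde{W}$ be the Wronskian of any $k$ of the functions $f_0, \ldots, f_{N-1}$.
By (\ref{eq:shift}), $|\widetilde{W} (w)| e^{-k d |v_A|^2 |w|^2/2}$ is the modulus of the value of $\delta_{x + wv, 0} \wedge \dotsb \wedge \delta_{x + wv, k-1}$ on the corresponding $k$ basis vectors.
These vectors have norm at most $e^{C d |w|}$ at $x + wv$.
Since $\psi_k (x + wv) \le m_k \le \psi_k (x) + \log K$, we get
\begin{equation}
\label{eq:wr}
|\widetilde{W} (w)| \le K e^{C k d (|w| + |w|^2)} e^{\psi_k (x)} \qquad (w \in \C).
\end{equation}

\begin{lem}
\label{lem:jet}
For a good point $x$ and $s \in V_d$, we have
\[ |\rho_x s (0)| \le [s]_x \le K^{CN} j_0 (\rho_x s). \]
\end{lem}

\begin{proof}
The first inequality is $|c_0| e^{\psi_1 (x)} \le \kappa_1 p_1 (s, x)$.

Put $W_0 := 1$ and $W_k := \Wr (f_0, \ldots, f_{k-1})$, so that $|W_k (0)| = e^{\psi_k (x)}$.
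On the disc $|w| \le 1/(Nd)$, the right hand side of (\ref{eq:wr}) is at most $C K |W_k (0)|$.
We draw two consequences.
By the Schwarz lemma, there is a radius $\sigma = K^{-C}$ such that
\begin{equation}
\label{eq:unit}
\frac{1}{2} \le \Big| \frac{W_k (w)}{W_k (0)} \Big| \le \frac{3}{2} \qquad (|w| \le \sigma, ~ 0 \le k \le N).
\end{equation}
Next, the derivative of $\Wr (f_0, \ldots, f_{k-2}, f_k)$ at $0$ has modulus $b_k (x) |W_k (0)|$.
Cauchy's inequality gives $b_k (x) \le C K N d$, and then (\ref{eq:b}) gives
\begin{equation}
\label{eq:kappa}
\kappa_{k+1} \le K^C \kappa_k.
\end{equation}

Let $Q$ be the Taylor polynomial of $\rho_x s$ of degree $N-1$.
For $0 \le k < N$ we put
\[ h_k := \frac{\Wr (f_0, \ldots, f_{k-1}, Q)}{W_{k+1}}. \]
These functions are holomorphic on $|w| \le \sigma$, and $h_k (0) = c_k$.
Jacobi's identity for Wronskians reads
\[ h_{k-1}' = \frac{W_{k-1} W_{k+1}}{W_k^2} \, h_k. \]
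By (\ref{eq:unit}) we get $b_k (x) |h_k| \le 9 |h_{k-1}'|$ and $e^{\psi_1 (x)} |h_0| \le 2 N j_0 (\rho_x s)$ on $|w| \le \sigma$.
We apply Cauchy's inequality successively on the discs of radii $\sigma (1 - k/N)$ and obtain
\[ e^{\psi_1 (x)} b_1 (x) \dotsb b_k (x) |c_k| \le (9N/\sigma)^k \cdot 2 N j_0 (\rho_x s). \]
The coefficient of $|c_k|$ is $e^{\psi_{k+1} (x) - \psi_k (x)} \ge \kappa_{k+1}/K$.
Thus $\kappa_{k+1} |c_k| \le K^{CN} j_0 (\rho_x s)$ for every $k$.
By (\ref{eq:kappa}), the same bound with a larger $C$ holds for $\kappa_k |c_i|$ whenever $i < k$.
This proves the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prop}}

Take $x$ as in Proposition \ref{prop:good}.
Property (2) follows from (\ref{eq:wr}) with $k = N$.

To prove (1), let $f = \rho_x s$, $w \in S_R$ and $|z| = 4R$.
The points $w$ and $z$ are joined in $\Gamma$ by a path of length at most $60 R$.
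By (\ref{eq:shift}), Lemma \ref{lem:path} and Lemma \ref{lem:jet}, we have
\[ |f (z)| \le e^{8 d R^2} [s]_{x + zv} \le e^{C d R^2} K^{CN} [s]_{x + wv} \le e^{C d R^2} K^{CN} j_0 (\rho_{x + wv} s). \]
Expanding the exponential factor in (\ref{eq:shift}), we get $j_0 (\rho_{x + wv} s) \le e^{d |w|} j_w (f)$.
Now (1) follows by the maximum principle, since $N \log K = C_1 (N^2/d) \log (NR)$. \qed

\section{Wronskian and number of zeros}
\label{sec:wr}

\subsection{Gram determinant of a space of polynomials}
\label{sec:KP}

Let $f_1, \ldots, f_N$ be linearly independent polynomials, and let $w_1, \ldots, w_l$ be the zeros of their Wronskian, repeated with multiplicity.
For a partition $\nu = (\nu_1 \ge \dotsb \ge \nu_N \ge 0)$, the Pl\"ucker coordinate is
\[ \mathrm{Pl}_\nu := \det \big( f_j^{(\nu_i + N - i)} (0) \big)_{i, j}. \]
We denote by $\chi^\nu$ the irreducible character of $\mathfrak{S}_{|\nu|}$ associated to $\nu$.

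\begin{thm}[Theorem 1.3 (v) in \cite{KP}]
\label{thm:KP}
Consider the elements
\[ \beta^\nu := \sum_{\substack{X \subset \{ 1, \ldots, l \} \\ |X| = |\nu|}} \Big( \sum_{\sigma \in \mathfrak{S}_X} \chi^\nu (\sigma) \sigma \Big) \prod_{i \notin X} (-w_i) \in \C [\mathfrak{S}_l]. \]
In some irreducible representation of $\mathfrak{S}_l$ they have a common eigenvector whose eigenvalues are the numbers $\mathrm{Pl}_\nu$, up to a common nonzero factor.
\end{thm}

We use the Hardy norms $\| \sum_i a_i z^i \|_\varrho^2 := \sum_i |a_i|^2 \varrho^{2i}$, and write $\mathcal{G} (\varrho)$ for the Gram determinant of $f_1, \ldots, f_N$ with respect to $\| \cdot \|_\varrho$.

\begin{prop}
\label{prop:gram}
If no $w_i$ is zero, then for every $r > 0$ we have
\[ \Big( \frac{\mathcal{G} (5r)}{\mathcal{G} (r)} \Big)^{1/2} \le 5^{N (N-1)/2} \prod_{i=1}^l \Big( 1 + \frac{10 r}{|w_i|} \Big). \]
\end{prop}

\begin{proof}
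Let $k = |\nu|$, and let $\mathsf{e}_k$ be the $k$-th elementary symmetric function of the numbers $1/|w_i|$.
In a unitary representation, $\sum_{\sigma \in \mathfrak{S}_X} \chi^\nu (\sigma) \sigma$ acts as $k!/\chi^\nu (1)$ times an orthogonal projection.
As $\beta^\emptyset = \prod_i (-w_i)$, Theorem \ref{thm:KP} gives
\[ |\mathrm{Pl}_\nu| \le \frac{k!}{\chi^\nu (1)} \, \mathsf{e}_k \, |\mathrm{Pl}_\emptyset|. \]
The maximal minors of the matrix of Taylor coefficients are $a_\nu = \mathrm{Pl}_\nu/\prod_i (\nu_i + N - i)!$.
By the hook content formula,
\[ \frac{\chi^\nu (1)}{k!} \prod_{i=1}^N \frac{(\nu_i + N - i)!}{(N - i)!} \]
is the dimension of an irreducible representation of $\mathrm{GL}_N$, so it is at least $1$.
Hence $|a_\nu| \le \mathsf{e}_k |a_\emptyset|$.

By the Cauchy--Binet formula, $\mathcal{G} (\varrho) = \varrho^{N (N-1)} \sum_\nu |a_\nu|^2 \varrho^{2 |\nu|}$.
There are at most $2^k$ partitions of $k$, so we get
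\[ 1 \le \frac{\mathcal{G} (\varrho)^{1/2}}{|a_\emptyset| \varrho^{N (N-1)/2}} \le \sum_k (2 \varrho)^k \mathsf{e}_k = \prod_i \Big( 1 + \frac{2 \varrho}{|w_i|} \Big). \]
We use the lower bound for $\varrho = r$ and the upper bound for $\varrho = 5r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wr}}
\label{sec:trunc}

We may assume $U \ge 1$.

\subsubsection{Truncation}

Put $\varepsilon := N^{-N}/10$.
Since $M \ge N \log N$, there is an integer $M' \le C M$ with $2^{-M'} e^M \le \varepsilon$.
Let $\tilde{f}$ denote the Taylor polynomial of $f \in \F$ of degree $M'$.
By (a) and Cauchy's inequality,
\begin{equation}
\label{eq:trunc}
\sup_{|z| \le 2R} |f - \tilde{f}| \le 2^{-M'} \sup_{|z| \le 4R} |f| \le \varepsilon j_w (f) \qquad (w \in S_R).
\end{equation}
In particular, $j_w (f - \tilde{f}) \le \varepsilon j_w (f)$.

Fix a basis of $\F$ with Wronskian $W$, and let $\widetilde{W}$ be the Wronskian of its truncation.
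By (a), the jet map $\F \to \C^N$ at $w \in S_R$ is an isomorphism.
The jet of $\tilde{f}$ is obtained from that of $f$ by a matrix $I + S$, where $S$ has norm at most $\varepsilon$ for the maximum norm.
The eigenvalues of $S$ have modulus at most $\varepsilon$, so
\begin{equation}
\label{eq:WW}
\frac{1}{2} \le |\widetilde{W} (w)/W (w)| \le 2 \qquad (w \in S_R).
\end{equation}
Thus the truncated basis is linearly independent and $\widetilde{W} (0) \neq 0$.

\subsubsection{Zeros of the truncated Wronskian}

Let $w_i$ be the zeros of $\widetilde{W}$.
There are at most $N M'$ of them.
Put $\mathcal{N} (\varrho) := \sum_i \log^+ (\varrho/|w_i|)$.
By Jensen's formula, (b) and (\ref{eq:WW}), we have $\mathcal{N} (\varrho) \le \log 4 + H_0 + H \varrho^2$ for $\varrho = 1, 2, 4, \ldots, R$.
It follows that for every $\varrho > 0$
\[ \mathcal{N} (\varrho) \le \log 4 + H_0 + H + 4 H \min \{ \varrho, R \}^2 + N M' \log^+ (\varrho/R). \]
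With $a = 10 r$, integration by parts gives
\begin{align}
\label{eq:sum}
\sum_i \log \Big( 1 + \frac{a}{|w_i|} \Big)
&= \int_0^\infty \frac{a \, \mathcal{N} (\varrho)}{(\varrho + a)^2} d\varrho
\\ \notag
&\le \log 4 + H_0 + H + 8 H a R + N M' \frac{a}{R}.
\end{align}

\subsubsection{Lower bound for the Gram determinant}

We have $j_0 (f) \le N^N \| f \|_r$ since $r \ge 1/N$.
So (\ref{eq:trunc}) gives $\| f - \tilde{f} \|_\varrho \le \| f \|_\varrho/10$ for $\varrho = r$ and $\varrho = 5r$.

Let $0 \neq f \in \F_0$.
For $|z_0| \le r$, the Blaschke factor $5r (z - z_0)/(25 r^2 - \bar{z}_0 z)$ has modulus $1$ on $|z| = 5r$ and modulus at most $1/2$ on $|z| = r$.
Dividing $f$ by $U$ such factors, we see that $\| f \|_{5r} \ge 2^U \| f \|_r$.
Hence
\[ \| \tilde{f} \|_{5r} \ge 2^{U-1} \| \tilde{f} \|_r \qquad (f \in \F_0). \]
On the other hand, $\| \tilde{f} \|_{5r} \ge \| \tilde{f} \|_r$ for all $f \in \F$.
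By the min-max principle, the Gram determinant of the truncated basis satisfies
\[ \big( \mathcal{G} (5r)/\mathcal{G} (r) \big)^{1/2} \ge 2^{(U-1) \dim \F_0}. \]
Comparing this with Proposition \ref{prop:gram} and (\ref{eq:sum}), we obtain the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

\subsubsection{Zeros of theta functions}

\begin{prop}
\label{prop:theta}
Let $s \in V_D$ and $x_0, v \in \g$ with $|v| \le 1$.
If $f (z) = s (x_0 + zv)$ is not identically zero, then for every $r > 0$
\[ \mathcal{Z} (f; r) \le C \Big( D^n + D^n r \sqrt{\log 2D} + D r^2 \Big). \]
\end{prop}

\begin{proof}
The case $v = 0$ is trivial, and by rescaling we may assume $|v| = 1$.

(i) Suppose first that $v$ is dense.
We put $d := 2D$, $N := \dim V_d$ and $U := \mathcal{Z} (f; r)$.
We may assume $r \ge 1/N$, as the asserted bound for $r = 1/N$ is $O (D^n)$.
Let $R$ be the least power of two with
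\[ R \ge \max \{ 2, 5r, R_0 \}, \qquad R_0 := \frac{N}{d} \sqrt{\log N}. \]
Since $R \ge R_0$, we have $\log (NR) \le C (R/R_0)^2 \log N$, that is,
\begin{equation}
\label{eq:balance}
\frac{N^2}{d} \log (NR) \le C d R^2.
\end{equation}

Take $x$ and $\F = \rho_x V_d$ as in Theorem \ref{thm:prop}.
We now move the zeros of $f$ to the leaf through $x$.
Let $y \in \C^g$ be the first component of $x_0 - x$, and let $s' := T_{x_0 - x} s \in V_D (y)$, where the translation has level $D$.
By (\ref{eq:square}),
\[ \F_0 := \rho_x \big( s' \cdot V_D (-y) \big) \]
is a subspace of $\F$.
Each of its elements is $f$ times an entire function.
By the injectivity of $\rho_x$ and (\ref{eq:dim}), we have $\dim \F_0 = \dim V_D \ge N/C$.

By (\ref{eq:balance}), Theorem \ref{thm:wr} applies with
\[ M = C d R^2, \qquad H = C N d, \qquad H_0 = C N d + C \frac{N}{d} \log (NR). \]
Dividing by $N$, we get $U \le C (N + \log (NR) + d r R)$.
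Since $R \le C (R_0 + r)$, this gives
\[ U \le C \big( N + N r \sqrt{\log N} + d r^2 \big), \]
which is the claim by (\ref{eq:dim}).

(ii) Suppose next that $\eta (\C^g)$ has codimension at most one in $\C^{n_a}$.
A vector which is not dense is annihilated by the differential of a homomorphism from $G$ onto a nontrivial abelian variety, onto $\Gm$, or onto $\Ga$.
In the first case the homomorphism factors through $A$, which has countably many abelian subvarieties.
In the second case it is determined by its restriction to $\Gm^{n_m}$.
In the third case its differential is a linear form vanishing on $\Omega$.
Since $\eta$ is conjugate linear, such a form depends only on $u$ and vanishes on $\eta (\C^g)$, so it is unique up to a scalar.

Thus the vectors which are not dense lie in countably many proper subspaces, and $v$ is a limit of dense unit vectors $v'$.
By Hurwitz's theorem, $s (x_0 + z v')$ has at least $\mathcal{Z} (f; r)$ zeros in $|z| \le 2r$ when $v'$ is close to $v$.
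As the constant in (i) is independent of the direction, the claim follows.

(iii) In the remaining case, write $\C^{n_a} = \eta (\C^g) \oplus \C^k$ orthogonally, with $k \ge 2$.
We denote the components in $\C^k$ by double primes and the other components by primes.
Substituting $u'' = x_0'' + \zeta v''$ in $s$, we obtain a theta function of level $D$ on the fixed group $G_1 = (G/\Ga^k) \times \Ga$.
The function $f$ is its restriction to the line through $(x_0', 0)$ with direction $(v', 1)$, whose norm is at most $\sqrt{2}$.
Since $\dim G_1 \le n$ and $G_1$ satisfies the assumption of (ii), we are done.
\end{proof}

\subsubsection{From theta functions to hypersurfaces}

Take $0 \neq \vartheta \in H^0 (A, L)$.
The open set $\pi^{-1} \{ \vartheta \neq 0 \}$ is affine, and any regular function on it belongs to $\vartheta^{-d} V_d$ for all large $d$.
Hence the embedding of $G$ is given, as a rational map, by $(s_0 : \dotsb : s_m)$ with $s_i \in V_{d_0}$ for a fixed $d_0$.
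Since the components of $\Theta$ have no common zero, we have $(s_0, \ldots, s_m) = \theta \cdot \Theta$ for an entire function $\theta \not\equiv 0$.
Thus
\[ \theta^D P (\Theta) \in V_{d_0 D}. \]
By Hurwitz's theorem, we may move $x$ slightly so that $\theta (x) \neq 0$, at the cost of doubling $r$.
Now Proposition \ref{prop:theta} applied to $\theta^D P (\Theta)$ proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:points}}
\label{sec:points}

Take monomials $Q_1, \ldots, Q_N$ forming a basis of the forms of degree $D$ modulo the ideal of $G$.
In this proof $N$ denotes their number, which is comparable to $D^n$.
Let $z_1, \ldots, z_N$ be any of the points to be counted, and put
\[ \Xi (\zeta) := \det \big( Q_i (\Theta (\zeta z_j v)) \big)_{i, j}. \]
This function vanishes at $\zeta = 0$ to order at least $N (N-1)/2$.
On the ball of radius $2$ in $\g$, the maximum norm $\| \Theta \|$ lies between two positive constants.
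The Schwarz lemma on $|\zeta| \le 2$ therefore gives
\[ \xi := \frac{|\Xi (1)|}{N! \prod_j \| \Theta (z_j v) \|^D} \le C^{ND} 2^{-N (N-1)/2}. \]
If $\xi \neq 0$, the product formula in $F$ gives $\log \xi \ge -\delta (N D h + \log N!)$.
These two inequalities are incompatible for $D = \lceil C (\delta h)^{1/(n-1)} \rceil$ with $C$ large.

For this $D$ all such determinants vanish, so some nonzero combination of the $Q_i$ vanishes at all the points to be counted.
It does not vanish identically along $\exp (\C v)$, since $v$ is dense.
Theorem \ref{thm:main} with $r = 1$ gives the claim. \qed

\section{Appendix: Elliptic illustration}

\subsection{Weierstrass functions with arbitrary frequencies}

We restate the estimate in the form of Tijdeman's theorem.

\begin{cor}
Fix Weierstrass functions $\wp_1, \ldots, \wp_g$ and an integer $q \ge 0$, and put $n = 1 + q + g$.
Let $P$ be a polynomial of degree $D \ge 1$, and let $\alpha_i, \beta_j, \gamma_i$ be complex numbers with $0 < |\alpha_i| \le \Delta$ and $|\beta_j| \le \Delta$.
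If
\[ f (z) = P \big( z, e^{\beta_1 z}, \ldots, e^{\beta_q z}, \wp_1 (\alpha_1 z + \gamma_1), \ldots, \wp_g (\alpha_g z + \gamma_g) \big) \]
is not identically zero, then
\[ \mathcal{Z} (f; r) \le C \Big( D^n + D^n r \Delta \sqrt{\log 2D} + D r^2 \Delta^2 \Big), \]
where $C$ depends only on $q$ and on the lattices.
\end{cor}

\begin{proof}
By rescaling $z$ we may assume $\Delta = 1$.
Let $G$ be the product of $\Ga \times \Gm^q$ and the elliptic curves, and let $L$ be the exterior product of the line bundles associated to their origins.
Let $\vartheta$ be the canonical section of $L$.
The rational function on $G$ defined by $P$ belongs to $\vartheta^{-2D} V_{2D}$.
We apply Proposition \ref{prop:theta} in the direction $(1, \beta, \alpha)$, which has bounded norm.
\end{proof}

\subsection{A degenerating direction}

\begin{eg}
\label{eg:degenerate}
On the square of an elliptic curve, consider $v = (1, 1 + \varepsilon)$ and
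\[ f_\varepsilon (z) = \wp ((1 + \varepsilon) z) - \wp (z). \]
The polynomial is fixed, but $f_\varepsilon \to 0$ away from the poles as $\varepsilon \to 0$.
So there is no lower bound for $f_\varepsilon$ in terms of the coefficients which is uniform in $v$.
Moreover, $\varepsilon^{-1} f_\varepsilon$ converges to $z \wp' (z)$, which is a function on the different group $\Ga \times E$.

In our proof this degeneration appears as $\kappa_N \to 0$.
It causes no loss because the weights $\kappa_k$ are built into the norm $[\, \cdot \,]_x$, and they cancel when Lemma \ref{lem:jet} is applied at both ends of a path.
\end{eg}

\end{document}
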